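\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ad}{ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\eps}{\varepsilon}

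\title{\bfseries\scshape Local law and eigenvalue rigidity for the Sachdev--Ye--Kitaev model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove local laws for the Sachdev--Ye--Kitaev Hamiltonian of $N$ Majorana fermions with $M=\binom Nq$ Gaussian couplings, far below the previously accessible scale $q/\sqrt N$. For fixed even $q$, the local law holds down to the scale $N^{-(q+1)/2}\log N$. Its error does not depend on the scale and is optimal up to a factor $\sqrt{\log N}$. We deduce rigidity and Gaussian fluctuations for individual bulk eigenvalues, a bound on the spectral form factor up to times of order $N^{(q+1)/2}$, and a pointwise expansion of the mean density of states. For $1\ll q\ll N$, which includes the double-scaled regime, we prove a bulk local law down to the scale $M^{-1/2+\eps}$. For $q$ proportional to $N$ we reach exponentially small scales. The proofs rest on the approximate positivity of a commutator.
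\end{abstract}

\section{Introduction and main results}

The Sachdev--Ye--Kitaev (SYK) model goes back to the random quantum magnet of \cite{SY} and was put in its present form by Kitaev \cite{Kit}. It describes $N$ Majorana fermions coupled, $q$ at a time, by $M=\binom Nq$ independent Gaussian variables. For fixed $q$, its Hamiltonian has dimension $D=2^{N/2}$ but contains only polynomially many random parameters.

The global spectrum is well understood. Feng, Tian and Wei \cite{FTW1} showed that the eigenvalue distribution converges to the Gaussian law if $q\ll\sqrt N$, to a $Q$-Gaussian law \cite{BS} if $q\asymp\sqrt N$, and to the semicircle law if $\sqrt N\ll q\le N/2$. In \cite{FTW2} they proved a central limit theorem for regular linear statistics, and left open the case of the number of eigenvalues in an interval. Fluctuations of the free energy are studied in \cite{KNNS}. The spectral edge was located by Basu, Kothari and Midha \cite{BKM} and by He \cite{He1}, and complete delocalization of the eigenvectors was proved in \cite{He2}.

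Much less is known about eigenvalues on small scales. To our knowledge, the only local law is that of Benigni and Cipolloni \cite[Theorem 1.4]{BC}. Let $q\le N^{1/2-\eps}$, and let $\alpha\sim q^2/N$ be the probability that two interaction terms anticommute. They construct deterministic profiles $\Phi_R$ such that, with high probability and for bounded $E$, the Stieltjes transform satisfies
\begin{equation}\label{eq:BC}
|s_N(E+\i\eta)-\Phi_R(E+\i\eta)|\le C_R\Big(\frac{\alpha^{R+1}}{\eta^{2R+2}}+\frac{\sqrt{\log M}}{\sqrt M\,\eta^{3/2}}\Big),\qquad (\log N)^\eps\sqrt\alpha\le\eta\le1 .
\end{equation}
Their proof is an expansion in $\alpha/\eta^2$, so it does not reach below $N^{-1/2}$ for any $q$.

In this article we go below that scale. For fixed $q$, we remove both powers of $\eta$ from \eqref{eq:BC} and extend the estimate to $\eta\gtrsim N^{-(q+1)/2}\log N$. For the quartic model this replaces $N^{-1/2}$ by $N^{-5/2}$, up to logarithms. The new scale is smaller than the size $M^{-1/2}$ of the eigenvalue fluctuations, which allows us to identify them. For $q\to\infty$ we prove a local law on superpolynomially small scales, without the restriction $q\ll\sqrt N$.

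Both proofs start from one observation. If we differentiate in the couplings and multiply by the interaction terms from the right, we obtain an operator whose commutator with left multiplication by $H$ is the covariance operator $\cS$ of the model. For even $q$, this operator is nonnegative up to an error of about $M^{-1/2}$. For fixed $q$, we turn this into a weighted energy estimate for the Fourier transform of $\e^{-\i tH}$ in the couplings. For growing $q$, we use it to show that a certain flux is monotone along the Wiener chaos. The location of the spectral edge then leaves only one possible value for the Stieltjes transform.

Positive commutators are a classical tool, due to Putnam, Kato and Mourre \cite{Put,Kato,Mou}. They were used on Gaussian probability spaces in \cite{DS}, and the commutator of left and right creation operators is familiar for $Q$-Gaussian algebras \cite{Shl}. The description of the SYK model by creation operators, and the use of the Johnson scheme in Lemma~\ref{lem:growth}, come from \cite{BKM}. The identities in Lemma~\ref{lem:turan} are Tur\'an-type formulas as in \cite{DN}. Cluster expansions for the SYK model, which we need at short times, appear in \cite{GPSZ,Zlo}. The profile $\Phi_R$ and the gradient computations in our concentration estimates are from \cite{BC}.

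\subsection{Definition of the model}
Let $N$ and $q$ be even, with $2\le q\le N/2$. Let $\gamma_1,\dots,\gamma_N$ be Hermitian $D\times D$ matrices with $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}$. For $S=\{i_1<\dots<i_k\}$ put $\Gamma_S=\i^{\binom k2}\gamma_{i_1}\cdots\gamma_{i_k}$. The letters $A,B$ in subscripts always denote $q$-subsets. We define
\[
H(x)=\frac1{\sqrt M}\sum_Ax_A\Gamma_A\quad(x\in\R^M),\qquad H=H(J),\qquad U(t)=\e^{-\i tH},
\]
where $J$ is a standard Gaussian vector. Let $\tr$ be the normalized trace. The parity operator $P=(-\i)^{N/2}\gamma_1\cdots\gamma_N$ commutes with $H$, and the normalized traces on its two eigenspaces are $\tr_\pm X=\tr X\pm\tr PX$. For $\tau\in\{\mathrm{Full},+,-\}$, we write $\lambda_1^\tau\le\dots\le\lambda^\tau_{D^\tau}$ for the eigenvalues in the sector $\tau$ and $\mu_{N,\tau}$ for their empirical measure. We set
\[
G(z)=(H-z)^{-1},\qquad s_{N,\tau}(z)=\tr_\tau G(z),\qquad z=E+\i\eta .
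\]
Conjugation by $\gamma_1$ preserves the law of $H$ and reverses the sign of $P$. Hence $\bar\mu_N=\E\mu_{N,\tau}$ does not depend on $\tau$. We denote its Stieltjes transform by $m_N$, and put $\phi(t)=\E\tr U(t)$. Let $\rho_G$ be the standard Gaussian density and $m$ its Stieltjes transform. Finally, $\alpha$ is the proportion of $q$-subsets having odd intersection with a given one, so that $\alpha\sim q^2/N$ when $q\ll\sqrt N$.

\begin{definition}\label{def:profile}
Define $d_r$ by the expansion $\log\phi(t)=-t^2/2+\sum_{r\ge1}d_r\alpha^rt^{2r+2}$ at $t=0$. Let $\hat\varrho_R(t)$ be the Taylor polynomial of order $R$ of
\[
u\mapsto\exp\Big(-\frac{t^2}2+\sum_{r\ge1}d_ru^rt^{2r+2}\Big),
\]
evaluated at $u=\alpha$. Let $\varrho_R$ be the function with $\int\e^{-\i tE}\varrho_R(E)\d E=\hat\varrho_R(t)$, and let $\Phi_R(z)=\i\int_0^\infty\e^{\i zt}\hat\varrho_R(t)\d t$ be its Stieltjes transform.
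\end{definition}

This is the profile of \cite[Definition 1.1]{BC}, whose recursion is the Laplace transform of $\phi'=(\log\phi)'\phi$, taken order by order in $\alpha$. We will see that $|d_r|\le\e^{r+1}$. Thus $\varrho_R$ is $\rho_G$ times a polynomial whose coefficients differ from those of $1$ by $O(\alpha)$. For fixed $q$ we write
\[
T=N^{\frac{q+1}2},\qquad \mathfrak E_R=N^{-R-1}+\sqrt{\frac{\log N}M}.
\]

\begin{theorem}\label{thm:fixed}
Fix an even $q\ge2$, an integer $R\ge0$ and $L>0$. There are constants $C_0=C_0(q)$ and $C=C(q,R,L)$ such that, for large $N$ and each $\tau$, with probability at least $1-N^{-L}$,
\[
\sup_{E\in\R}\ \sup_{\eta\ge C_0T^{-1}\log N}\big|s_{N,\tau}(E+\i\eta)-\Phi_R(E+\i\eta)\big|\le C\,\mathfrak E_R .
\]
\end{theorem}

For eigenvalue counting, the logarithm in the scale is not needed.

\begin{corollary}\label{cor:count}
In the setting of Theorem~\ref{thm:fixed}, with probability at least $1-N^{-L}$, every interval $I\subset\R$ satisfies
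\[
\Big|\mu_{N,\tau}(I)-\int_I\varrho_R\Big|\le C\big(\min(|I|,1)\,\mathfrak E_R+T^{-1}\big).
\]
\end{corollary}

The next result shows that, for $R\ge q/2$, the error in Theorem~\ref{thm:fixed} is optimal up to the factor $\sqrt{\log N}$. Let $\chi=\tr H^2-1=M^{-1}\sum_A(J_A^2-1)$, so that $\sqrt{M/2}\,\chi$ converges in law to $\mathcal N(0,1)$.

\begin{corollary}\label{cor:clt}
Fix an even $q\ge2$ and $\eps>0$, and define $\bar\lambda_j$ by $\int_{-\infty}^{\bar\lambda_j}\varrho_q=j/D^\tau$. Uniformly in $E\in\R$, $\eta\ge C_0T^{-1}\log N$ and $\eps\le j/D^\tau\le1-\eps$, the three quantities
\[
s_{N,\tau}(z)-\Phi_q(z)-\frac\chi2m''(z),\qquad
\mu_{N,\tau}((-\infty,E])-\int_{-\infty}^E\varrho_q+\frac\chi2E\rho_G(E),\qquad
\lambda_j^\tau-\Big(1+\frac\chi2\Big)\bar\lambda_j
\]
are $o(M^{-1/2})$ in probability.
\end{corollary}

To leading order, all bulk eigenvalues therefore fluctuate through one common Gaussian dilation. The second statement answers, for fixed even $q$, the question of \cite{FTW2} on counting statistics.

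We also control the spectral form factor for polynomially long times; the estimate in \cite{BC} concerns times of order $\sqrt{\log N}$. Moreover, away from the origin, the averaged law holds with no restriction on the scale.

\begin{corollary}\label{cor:sff}
Fix an even $q\ge2$, $R\ge0$ and $L,\eps>0$. There is $c=c(q)>0$ such that, for large $N$,
\[
\E|\tr_\tau U(t)|^2\le C\e^{-t^2/4}+N^{-L}\qquad\text{for }|t|\le cT .
\]
The measure $\bar\mu_N$ has a smooth density $\rho_N$ on $\R\setminus\{0\}$, and $|\rho_N(E)-\varrho_R(E)|\le CN^{-R-1}$ for $|E|\ge N^{-1/2+\eps}$.
\end{corollary}

We turn to growing $q$. For $Q\in[0,1]$, the $Q$-Gaussian law $\nu_Q$ is the symmetric probability measure with Jacobi coefficients $b_k^2=1+Q+\dots+Q^{k-1}$. It is the Gaussian law for $Q=1$ and the semicircle law for $Q=0$. Let $m_Q$ be its Stieltjes transform.

\begin{theorem}\label{thm:growing}
Let $q\to\infty$ be even, with $q\le N/2$ and $\e^{-2q^2/N}\to Q\in[0,1]$. Let $I$ be a compact interval in $\{E:(1-Q)E^2<4\}$. Assume one of the following:
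\begin{enumerate}
\item[(a)] $q=o(N)$ and $\eta_*=M^{-1/2+\eps}$, for a fixed $\eps\in(0,\frac12)$;
\item[(b)] $q\ge\delta N$ for a fixed $\delta>0$, and $\eta_*=\e^{-c_\delta N}$ with $c_\delta>0$ small enough.
\end{enumerate}
There is $c>0$ such that, for every fixed $\theta>0$, each $\tau$ and large $N$,
\[
\mathbb P\Big(\sup_{E\in I,\ \eta_*\le\eta\le1}\big|s_{N,\tau}(E+\i\eta)-m_Q(E+\i\eta)\big|>\theta\Big)\le\exp(-M^c).
\]
\end{theorem}

Since $\Gamma_{A^c}=\pm P\Gamma_A$, the models of orders $q$ and $N-q$ have the same law in each parity sector. Both theorems therefore transfer to orders larger than $N/2$.

\begin{remark}
One expects the local law to hold for all $\eta\ge D^{-1+\eps}$. We do not prove this. The smallest eigenvalue of $\cS$ is negative and, for fixed $q$, of order $N^{-q/2}$. Over a time of order $T$ it cancels the gain in our energy estimate. Note also that Theorem~\ref{thm:growing} gives no rate. For growing $q\le N^{1/2-\eps}$ it extends the range of \eqref{eq:BC}, but does not contain that estimate.
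\end{remark}

\section{Proof of the local law for fixed $q$}

The matrices $\Gamma_S$ form an orthonormal basis for $\langle X,Y\rangle=\tr X^*Y$. We write $\|\cdot\|_2$ for the associated norm and $\|\cdot\|$ for the operator norm. We call $|S|$ the \emph{degree} of $\Gamma_S$, denote by $\Pi_j$ the projection on degree $j$, and set $W_j(t)=\E\|\Pi_jU(t)\|_2^2$. In particular,
\[
W_0=\E|\tr U|^2,\qquad W_N=\E|\tr PU|^2 .
\]
Since $q$ is even, the covariance operator is diagonal in this basis:
\[
\cS[X]=\frac1M\sum_A\Gamma_AX\Gamma_A,\qquad \cS[\Gamma_S]=\kappa(|S|)\Gamma_S,\qquad\kappa(|S|)=\frac1M\sum_A(-1)^{|A\cap S|}.
\]
Let $\mathsf F_j$ be conjugation by the unitary $P\gamma_j$. It reverses the sign of $\gamma_j$ and fixes the other generators. Thus $\pi_j=(1-\mathsf F_j)/2$ projects on the monomials containing $\gamma_j$.

The following two lemmas are proved in Appendix~\ref{app}. The first holds for all even $q\le N/2$. Bounds like its part (ii) are known: see \cite{ACKK} and \cite[Proposition 3.1]{BC} for fixed $q$, and the estimate of Leone and Bittel quoted in \cite{TS}.

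\begin{lemma}\label{lem:basic}
Put $\sigma=(2\e)^qM^{-1/2}$ and $\ell^2=(\e N/q)^{q/2}/M$, so that $\ell^2\le\sigma$.
\begin{enumerate}
\item[(i)] There are $r_1,\dots,r_{q/2}\in[0,2\sqrt{qN}]$ such that
\begin{equation}\label{eq:kraw}
\kappa(j)=\frac1{q!\,M}\prod_{i=1}^{q/2}\big((N-2j)^2-r_i^2\big).
\end{equation}
Moreover, $\cS\ge-\sigma$.
\item[(ii)] For real $\theta$ and $1\le k\le N$, we have $\|\sum_{|S|=k}\theta_S\Gamma_S\|\le(\e N/k)^{k/4}|\theta|$. In particular, $\|H(\theta)\|\le\ell|\theta|$.
\item[(iii)] We have $\E\|H\|\le\sqrt{2N}$, $\E\tr\e^{bH}\le\e^{b^2/2}$ for real $b$, and $\sum_{j\ge nq}W_j(t)\le(2\e t^2/n)^n$ for $n\ge1$.
\end{enumerate}
\end{lemma}

In the rest of this section $q$ is fixed, constants may depend on it, and $N$ is large. Note that $\sigma T\asymp\sqrt N$.

\begin{lemma}\label{lem:comm}
The seminorm $g(x)=\|\sum_j(\pi_jH(x))^2\|^{1/2}$ satisfies $g(x)\le C\sqrt\sigma N^{-1/4}|x|$ and $\E g(J)\le C$. If $Y$ has degree at most $l$, then $\|[H(x),Y]\|\le C_l\,g(x)\|Y\|$.
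\end{lemma}

Put $n_*=\lfloor N/(8q)\rfloor$ and $t_1=c_1\sqrt N$, where $c_1>0$ is a small constant. By Lemma~\ref{lem:basic}(iii),
\begin{equation}\label{eq:size}
\sum_{j>N/8}W_j(t)\le\min(1,t^2)\,\e^{-n_*}\qquad\text{for }0\le t\le t_1 .
\end{equation}

\subsection{Short times}

\begin{proposition}\label{pro:short}
If $c_1$ is small enough, then for $0\le t\le t_1$,
\[
|\phi(t)-\hat\varrho_R(t)|\le C_R(t^2/N)^{R+1}\e^{-t^2/4},\qquad W_0(t)+W_q(t)\le C\e^{-t^2/4}.
\]
For fixed $t$, we have $W_q(t)\to t^2\e^{-t^2}$ and $\phi'(t)\to-t\e^{-t^2/2}$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Let $f_A:[0,1]\to\mathbb C$ be bounded functions. Let $Z$ be the expected normalized trace of the time-ordered exponential of $u\mapsto M^{-1/2}\sum_Af_A(u)J_A\Gamma_A$ on $[0,1]$. Take independent uniform chords $\mathsf c_i=(A_i,u_i,v_i)$ with $u_i,v_i\in[0,1]$, and give them the weights $\omega(\mathsf c_i)=\frac12f_{A_i}(u_i)f_{A_i}(v_i)$. Wick's formula gives
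\[
Z=\sum_{n\ge0}\frac1{n!}\,\E\prod_{i\le n}\omega(\mathsf c_i)\prod_{i<j\le n}(1+h_{ij}),
\]
where $h_{ij}=-2$ if the two chords cross and $|A_i\cap A_j|$ is odd, and $h_{ij}=0$ otherwise.

The $n$th term of the Mayer series of $\log Z$ is obtained by replacing the last product with $\sum_{\mathsf G}\prod_{ij\in\mathsf G}h_{ij}$, where $\mathsf G$ runs over connected graphs on $n$ vertices. As $|1+h_{ij}|\le1$, Penrose's inequality \cite{Pen} bounds this sum in modulus by $\sum_{\mathsf T}\prod_{ij\in\mathsf T}|h_{ij}|$, where $\mathsf T$ runs over trees. Each of the $n^{n-2}$ trees has expectation at most $(2\alpha)^{n-1}$. The $n$th term is therefore at most $\e^n(2\alpha)^{n-1}\|\omega\|_\infty^n$ in modulus. When $\alpha\|\omega\|_\infty$ is small, the series converges and
\begin{equation}\label{eq:mayer}
\log Z=\E\omega+O(\alpha\|\omega\|_\infty^2).
\end{equation}

The choice $f_A=-\i t$ gives $Z=\phi(t)$ and $|d_r|\le\e^{r+1}$. The function in Definition~\ref{def:profile} is thus bounded by $\e^{-t^2/4}$ on the disc $|u|\le c/t^2$, and Cauchy's estimate proves the first claim. The limit of $\phi'$ follows because $\phi(t)\to\e^{-t^2/2}$ locally uniformly in the complex plane.

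Next fix a set $S$. Take $f_A=-2\i t$ on $[0,\frac12]$ and $f_A=2\i t(-1)^{|A\cap S|}$ on $(\frac12,1]$. Then \eqref{eq:mayer} reads
\[
Z_S:=\E\tr(U\Gamma_SU^*\Gamma_S)=\exp\big(-t^2(1-\kappa(|S|))+O(\alpha t^4)\big).
\]
Let $S$ contain each index independently with probability $(1-r)/2$, where $0<r<1$. Since $U$ only contains monomials of even degree, $\E_SZ_S=\sum_jW_j(t)r^j$. For $r=\frac12$, \eqref{eq:kraw} shows that $\kappa(|S|)\le\frac12$ outside an event of probability $\e^{-cN}$. As $|Z_S|\le1$, we get $\sum_j2^{-j}W_j(t)\le\e^{-t^2/4}+\e^{-cN}$, which proves the second claim. For fixed $t$ and $r$, we have $\kappa(|S|)\to r^q$ in probability. Hence $\sum_jW_j(t)r^j\to\exp(-t^2(1-r^q))$, and the coefficient of $r^q$ converges to $t^2\e^{-t^2}$.
\end{proof}

\subsection{Long times}
The main estimate is the following.

\begin{proposition}\label{pro:long}
There is $c_2\in(0,1)$ such that, for every fixed $L$ and large $N$, we have $W_0(t)+W_N(t)\le N^{-L}$ for $t_1\le t\le c_2T$.
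\end{proposition}

We take the Fourier transform in the couplings. Let $\Upsilon$ be the standard Gaussian density on $\R^M$, and define the matrix-valued function
\[
\psi(t,x)=(4\pi)^{-M/2}\int_{\R^M}\e^{\i J\cdot x/2}\,\e^{-\i tH(J)}\sqrt{\Upsilon(J)}\d J .
\]
Plancherel's formula gives $\int\|\Pi_j\psi\|_2^2\d x=W_j(t)$. Shifting the contour by $\i x$ shows that $\psi$ and its derivatives have Gaussian decay in $x$. Moreover,
\[
\partial_t\psi=-\frac2{\sqrt M}\sum_A\Gamma_A\partial_A\psi,\qquad\psi(0,x)=\sqrt{\Upsilon(x)}\,\Id .
\]
Let $V(x)$ be a locally Lipschitz Hermitian matrix which, together with its gradient, grows at most exponentially. Integration by parts gives
\begin{equation}\label{eq:energy}
\frac{\mathrm d}{\mathrm dt}\int\tr(\psi^*\psi V)\d x=\frac2{\sqrt M}\sum_A\int\tr(\psi^*\Gamma_A\psi\,\partial_AV)\d x .
\end{equation}
We first use \eqref{eq:energy} with scalar weights, to show that $\psi$ stays in a good region.

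\begin{lemma}\label{lem:transport}
If $f:\R^M\to\R$ is $\lambda$-Lipschitz, then for $t\ge0$,
\begin{equation}\label{eq:speed}
\int\e^{f}\|\psi\|_2^2\d x\le\e^{2\lambda\sqrt\sigma\,t}\,\E\e^{f(J)} .
\end{equation}
Put $\nu(x)=\|H(x)\|+N^{1/4}g(x)$. There is a constant $C_1$ such that the set $\cG=\{\nu\le C_1\sqrt N\}$ satisfies
\begin{equation}\label{eq:bad}
\int_{\cG^c}\e^{\nu/2}\|\psi\|_2^2\d x\le\e^{-\sqrt N}\qquad\text{for }0\le t\le T .
\end{equation}
\end{lemma}

\begin{proof}
For $V=\e^f\Id$, the right-hand side of \eqref{eq:energy} is $2\int\e^f\tr(\psi^*H(\nabla f)\psi)$. Lemma~\ref{lem:basic}(ii) and Gr\"onwall's inequality give \eqref{eq:speed}. By Lemmas~\ref{lem:basic} and~\ref{lem:comm}, $\nu$ is $C\sqrt\sigma$-Lipschitz and $\E\nu(J)\le C\sqrt N$. Gaussian concentration and \eqref{eq:speed} then give $\int\e^\nu\|\psi\|_2^2\le\e^{C\sqrt N}$ for $t\le T$. This implies \eqref{eq:bad}.
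\end{proof}

Fix a large $K$ and set $\beta=K\log N/\sqrt N$. Let $\sR=\sR(x)$ be right multiplication by $H(x)$, which is self-adjoint for $\langle\cdot,\cdot\rangle$. Define
\[
w=\sum_jw(j)\Pi_j,\qquad w(j)=\Big(\frac{N+(N-2j)^2}{N^2}\Big)^{q/4}.
\]
The next lemma says that the approximate positivity of $\cS$ survives conjugation by $\e^{\beta\sR}$.

\begin{lemma}\label{lem:pos}
There are $c,C>0$, independent of $K$, such that for $N\ge N_0(K)$, $x\in\cG$ and $b\in[-\beta,\beta]$,
\[
\Re\big(\e^{b\sR}\cS\e^{-b\sR}\big)\ge c\,w^2-C\sigma .
\]
\end{lemma}

\begin{proof}
If $(N-2j)^2\ge8qN$, then \eqref{eq:kraw} gives $\kappa(j)\ge2^{-q}w(j)^2$. Otherwise $w(j)^2\le C\sigma$ and $\kappa(j)\ge-\sigma$. Hence
\begin{equation}\label{eq:Sw}
\cS\ge2^{-q}w^2-C\sigma .
\end{equation}
For $|j-j'|\le q$, we have $w(j')\le Cw(j)$. Differentiating \eqref{eq:kraw}, we also have $|\kappa(j)-\kappa(j')|\le CN^{-1/2}w(j)w(j')$. Now $\sR$ is the sum over $|d|\le q$ of the operators $\sum_j\Pi_{j+d}\sR\Pi_j$, and each of them has norm at most $\|\sR\|\le C_1\sqrt N$. Therefore
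\[
\|w\sR w^{-1}\|+\|w^{-1}\sR w\|\le C\sqrt N,\qquad\|w^{-1}[\sR,\cS]w^{-1}\|\le C .
\]
By induction, $\|w^{-1}(\ad_\sR^i\cS)w^{-1}\|\le C^iN^{(i-1)/2}$ for $i\ge1$.

We need a second bound on these commutators. We have $(\ad_\sR^k\cS)[Y]=\pm M^{-1}\sum_A\Gamma_AY\ad_{H(x)}^k(\Gamma_A)$, and $g\le C_1N^{1/4}$ on $\cG$. Applying Lemma~\ref{lem:comm} $k$ times gives $\|\ad_\sR^k\cS\|\le C_kN^{k/4}$.

Expand $\e^{b\sR}\cS\e^{-b\sR}$ in $b$ by Taylor's formula, with a remainder of order $k$. The remainder has norm at most
\[
\e^{2\beta\|\sR\|}\beta^k\|\ad^k_\sR\cS\|\le C_kN^{2C_1K}(K\log N)^kN^{-k/4}.
\]
This is at most $\sigma$ for a suitable fixed $k=k(K)$. The terms of orders $1,\dots,k-1$ add up to $wXw$, where $\|X\|\le k(CK\log N)^kN^{-1/2}=o(1)$. We conclude with \eqref{eq:Sw}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:long}]
Below, $c$ and $C$ do not depend on $K$. Put $Y(t,x)=\psi(t,x)\e^{-\beta H(x)}$ and $\cE(t)=\int\|Y\|_2^2\d x$. We apply \eqref{eq:energy} with $V=\e^{-2\beta H(x)}$, for which Duhamel's formula gives
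\[
\partial_AV=-\frac1{\sqrt M}\int_{-\beta}^\beta\e^{-(\beta+b)H(x)}\,\Gamma_A\,\e^{-(\beta-b)H(x)}\d b .
\]
We obtain
\[
\cE'(t)=-2\int\!\!\int_{-\beta}^\beta\big\langle Y,\e^{b\sR}\cS\e^{-b\sR}Y\big\rangle\d b\d x .
\]
The integrand is at most $\e^{2\beta\nu}\|\psi\|_2^2$ in modulus. Using \eqref{eq:bad} on $\cG^c$ and Lemma~\ref{lem:pos} on $\cG$, we get
\begin{equation}\label{eq:Eprime}
\cE'(t)\le-c\beta\int_\cG\|wY\|_2^2\d x+C\beta\sigma\,\cE(t)+\e^{-\sqrt N}\qquad\text{for }t\le T.
\end{equation}

Suppose first that $t\le t_1$. On $\cG$ we have $\|\e^{-\beta H(x)}\|\le N^{C_1K}$. Also, $\e^{-\beta H(x)}$ is within $\e^{-n_*}$, in operator norm, of its Taylor polynomial of order $n_*$, which has degree at most $N/8$. Together with \eqref{eq:size}, this gives $\sum_{j>N/4}\int_\cG\|\Pi_jY\|_2^2\le\e^{-\sqrt N}$. Since $w(j)^2\ge2^{-q}$ for $j\le N/4$, and using \eqref{eq:bad} again,
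\[
\int_\cG\|wY\|_2^2\d x\ge2^{-q}\big(\cE(t)-2\e^{-\sqrt N}\big).
\]
Thus $\cE'\le-c\beta\cE+2\e^{-\sqrt N}$ on $[0,t_1]$. As $\cE(0)=\E\tr\e^{-2\beta H}\le2$, it follows that $\cE(t_1)\le3N^{-cc_1K}$. For $t_1\le t\le T$ we drop the first term in \eqref{eq:Eprime} and find
\[
\cE(t)\le4N^{-cc_1K}\e^{C\beta\sigma t}.
\]

Finally, let $Z\in\{\Id,P\}$. We have both $|\tr Z\psi|\le\|\psi\|_2$ and $|\tr Z\psi|\le\|Y\|_2\|\e^{\beta H(x)}\|_2$. The function $\log\tr\e^{2\beta H(x)}$ is $2\beta\sqrt\sigma$-Lipschitz. By the Cauchy--Schwarz inequality and \eqref{eq:speed},
\[
\E|\tr ZU(t)|^2=\int|\tr Z\psi|^2\d x\le\cE(t)^{1/2}\Big(\int\|\psi\|_2^2\tr\e^{2\beta H(x)}\d x\Big)^{1/2}\le CN^{-cc_1K/2}\e^{C\beta\sigma t}.
\]
For $t\le c_2T$ we have $\beta\sigma t\le Cc_2K\log N$. If $c_2$ is small, independently of $K$, the last bound is at most $CN^{-cc_1K/4}$. Since $K$ is arbitrary, the proof is complete.
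\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Put $T'=c_2T$ and
\[
\mathcal J=\int_0^{T'}(1+t^{-1})\,|\tr_\tau U(t)-\hat\varrho_R(t)|\d t .
\]
Propositions~\ref{pro:short} and~\ref{pro:long}, together with \eqref{eq:size} and $|\phi|^2\le W_0$, give
\begin{equation}\label{eq:J}
\mathcal J\le\int_0^{\log N}(1+t^{-1})\,|\tr U(t)-\phi(t)|\d t+CN^{-R-1}+\mathcal J',
\end{equation}
where $\mathcal J'\ge0$ has expectation smaller than any fixed power of $N^{-1}$.

We have $\partial_A\tr U=-\i tM^{-1/2}\tr\Gamma_AU$, so that $|\nabla\tr U|=tM^{-1/2}\|\Pi_qU\|_2$. Moreover, $\|\Pi_qU\|_2$ is $tM^{-1/2}$-Lipschitz in $J$. The Gaussian $L^k$ Poincar\'e inequality, applied twice, gives for $k\ge2$
\[
\|\tr U(t)-\phi(t)\|_{L^k}\le Ct\sqrt{k/M}\,\Big(\sqrt{W_q(t)}+Ct\sqrt{k/M}\Big).
\]
Take $k=(L+1)\log N$. By Proposition~\ref{pro:short}, the integral in \eqref{eq:J} has $L^k$ norm at most $C\sqrt{k/M}$. Markov's inequality shows that $\mathcal J\le C\mathfrak E_R$ with probability at least $1-N^{-L}$.

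Since $s_{N,\tau}(z)=\i\int_0^\infty\e^{\i zt}\tr_\tau U(t)\d t$, we have
\[
|s_{N,\tau}(z)-\Phi_R(z)|\le\mathcal J+C\eta^{-1}\e^{-\eta T'} .
\]
For $\eta\ge C_0T^{-1}\log N$ and $C_0$ large, the last term is at most $C/M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
For a bounded interval $I$, Selberg's construction \cite{Vaa} gives functions $f_-\le\mathbf 1_I\le f_+$ with $\|f_\pm-\mathbf 1_I\|_1=2\pi/T'$ and with $\hat f_\pm$ supported in $[-T',T']$. In particular, $|\hat f_\pm(t)|\le\min(|I|,2/|t|)+2\pi/T'$. Integrating $f_\pm$ against $\mu_{N,\tau}-\varrho_R$ yields
\begin{equation}\label{eq:selberg}
\Big|\mu_{N,\tau}(I)-\int_I\varrho_R\Big|\le C\min(|I|,1)\,\mathcal J+C\,\frac{\|\varrho_R\|_\infty+\mathcal J}{T'} .
\end{equation}
Unbounded intervals follow by taking limits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clt}]
Let $\xi(t)=\tr U(t)-\phi(t)+\frac12\chi t^2\e^{-t^2/2}$. Since $\E\tr HU=\i\phi'$, the Poincar\'e inequality gives
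\[
M\,\E|\xi(t)|^2\le t^2\,\E\big\|\Pi_qU+\i t\e^{-t^2/2}H\big\|_2^2=t^2\big(W_q(t)+2t\e^{-t^2/2}\phi'(t)+t^2\e^{-t^2}\big).
\]
By Proposition~\ref{pro:short}, this tends to zero for each $t$, and it is at most $Ct^2\e^{-t^2/4}$ for $t\le\log N$. By dominated convergence, $\E\int_0^{\log N}(1+t^{-1})|\xi|\d t=o(M^{-1/2})$.

Now replace $\varrho_R$ by $\varrho_q+\frac12\chi\rho_G''$ in the definition of $\mathcal J$. As in \eqref{eq:J}, we get $\E\mathcal J=o(M^{-1/2})$. The first two statements follow as in the two preceding proofs, because $T^{-1}=o(M^{-1/2})$. The third follows by inverting the second, since $\varrho_q\to\rho_G$ uniformly and $\rho_G$ is bounded below on compact sets.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sff}]
The first statement follows from Propositions~\ref{pro:short} and~\ref{pro:long} and \eqref{eq:size}.

For the second, note that $|J|$ is independent of $J/|J|$. The density $h$ of $\log|J|$ satisfies
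\[
|\hat h(u)|=\prod_{k\ge0}\Big(1+\frac{u^2}{(M+2k)^2}\Big)^{-1/2}\le\Big(1+\frac{u^2}{9M^2}\Big)^{-M/2},
\]
so that $\|h^{(l)}\|_\infty\le C_lM^{(l+1)/2}$. On each half-line, the image of $\bar\mu_N$ under $\log|\cdot|$ is the convolution of $h$ with a measure of mass at most one. Hence $\rho_N$ exists, and $|\rho_N^{(l)}(E)|\le C_l(\sqrt M/|E|)^{l+1}$.

Let $k$ be a Schwartz function such that $\hat k$ is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. Put $k_{T'}(E)=T'k(T'E)$. Propositions~\ref{pro:short} and~\ref{pro:long} give $\|k_{T'}*\bar\mu_N-\varrho_R\|_\infty\le CN^{-R-1}$. All moments of $k$ of positive order vanish. Expanding $\rho_N$ on $[E-|E|/2,E+|E|/2]$, and using the decay of $k$ outside this interval, we get
\[
|k_{T'}*\bar\mu_N(E)-\rho_N(E)|\le C_lT\Big(\frac{\sqrt M}{|E|T}\Big)^l\le C_lTN^{-\eps l}\qquad\text{for }|E|\ge N^{-1/2+\eps}.
\]
It remains to take $l$ large.
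\end{proof}

\section{Proof of the local law for growing $q$}

We work under the assumptions of Theorem~\ref{thm:growing} and use two results from the literature. First, all moments of $\bar\mu_N$ converge to those of $\nu_Q$ \cite{FTW1}. Second, \cite[Theorem 1.3(ii)]{He1} states that $\frac12\lambda_{\max}(H)(1-\e^{-2q^2/N})^{1/2}\to1$ almost surely when $q\to\infty$ and $q\le N/2$; for $q\ll\sqrt N$ see also \cite{BKM}.

In case (a), we have $C^q=M^{o(1)}$ for every constant $C$. Hence $\ell^2/\eta_*\le\sigma/\eta_*\to0$. In case (b), the entropy bound $M\ge(N/q)^q\e^{q/2}/(N+1)$ gives $\ell^2\le(N+1)2^{-q/2}$, so that again $\ell^2/\eta_*\to0$. The extreme eigenvalues are $\ell$-Lipschitz in $J$, and $-H$ has the same law as $H$. Gaussian concentration therefore turns the edge result into
\begin{equation}\label{eq:edge}
\E\|H\|\le(2+o(1))\,(1-\e^{-2q^2/N})^{-1/2}.
\end{equation}

In this section $\langle X,Y\rangle=\E\tr X^*Y$ is the inner product on random matrices, and $\|\cdot\|_2$ is the corresponding norm. Define
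\[
\sa X=\frac1{\sqrt M}\sum_A\Gamma_A\,\partial_AX,\qquad\sbb X=\frac1{\sqrt M}\sum_A(\partial_AX)\,\Gamma_A,
\]
where $\partial_A=\partial/\partial J_A$. These operators lower the order of the Wiener chaos by one. Since $\partial_A^*=J_A-\partial_A$, we have
\begin{equation}\label{eq:ccr}
(\sa+\sa^*)X=HX,\qquad(\sbb+\sbb^*)X=XH,\qquad[\sa+\sa^*,\sbb^*]=\cS .
\end{equation}

Until the final proof we take $\eta=\eta_*$ and $z=E+\i\eta$, and all estimates are uniform in $E\in I$. We write $G=G(z)$, $m_N=m_N(z)$ and $y=\Im m_N$. Let $G=\sum_{k\ge0}G_k$ be the chaos decomposition. Applying $\mathsf F_j$ to $G$ amounts to reversing the signs of the $J_A$ with $j\in A$. Hence the Hermite coefficient of $G$ indexed by $A_1,\dots,A_k$ is a multiple of $\Gamma_{A_1\triangle\cdots\triangle A_k}$. In particular, $G_0=m_N\Id$, and $G_k$ has degree at most $kq$.

The quantity that we follow along the chaos is
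\[
\Delta_n=\Re(1+zm_N)+\sum_{k=0}^n\langle G_k,\cS G_k\rangle .
\]
We first bound it from above, using the spectral edge. Put $\Omega_N=\big(4/(1-\e^{-2q^2/N})-E^2\big)^{1/2}$, which is bounded away from zero.

\begin{lemma}\label{lem:upper}
We have $\Delta_n\le(1+o(1))\,\Omega_Ny+o(1)(1+|m_N|)$. This holds uniformly in $n\ge0$ in case (a), and for $n=0$ in case (b).
\end{lemma}

\begin{proof}
We claim that every $X$ in the Gaussian Sobolev space satisfies
\begin{equation}\label{eq:numrad}
|\langle X,\sa X\rangle|\le\tfrac12\,\E\|H\|\cdot\|X\|_2^2+\ell\,\|X\|_2\|\nabla X\|_2 .
\end{equation}
By density we may take $X$ polynomial. Multiplying its $k$th chaos by $\e^{\i k\vartheta}$ does not change the right-hand side, so we may assume that $\langle X,\sa X\rangle\ge0$. Put $h=\tr X^*X$. Then $2\langle X,\sa X\rangle=\langle X,HX\rangle\le\E[\|H\|h]$. Let $(P_s)$ be the Ornstein--Uhlenbeck semigroup. Since $\|H\|$ is $\ell$-Lipschitz,
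\[
\operatorname{Cov}(\|H\|,h)=\int_0^\infty\e^{-s}\,\E\big[\nabla h\cdot P_s\nabla\|H\|\big]\d s\le\ell\,\E|\nabla h|\le2\ell\,\|X\|_2\|\nabla X\|_2 .
\]
This proves \eqref{eq:numrad}.

Let $b=\langle\Im G,\cS\Im G\rangle$ and $b'=\langle\Re G,\cS\Im G\rangle$, which are real. From $\partial_AG=-M^{-1/2}G\Gamma_AG$ and $GG^*=\eta^{-1}\Im G$ we obtain
\[
\langle G,\sa G\rangle=-\frac{b'+\i b}\eta,\qquad\|G\|_2^2=\frac y\eta,\qquad\|\nabla G\|_2^2=\frac b{\eta^2}.
\]
So \eqref{eq:numrad} gives $|b'+\i b|\le\frac12\E\|H\|\,y+\ell\sqrt{yb/\eta}$. As $\ell^2/\eta\to0$, \eqref{eq:edge} implies
\[
4(b^2+b'^2)\le(1+o(1))(\Omega_N^2+E^2)\,y^2 .
\]
Gaussian integration by parts gives $1+zm_N=-\E\tr(G\,\cS[G])$. The real part of this identity says that $\Delta_\infty=2b$, and the imaginary part says that $2b'=-Ey-\eta\Re m_N$. Hence
\[
\Delta_\infty=2b\le(1+o(1))\,\Omega_Ny+C\eta|m_N| .
\]
In case (a), $\cS\ge-\sigma$ gives $\Delta_n\le\Delta_\infty+\sigma y/\eta$, and we are done.

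In case (b), write
\[
\Delta_\infty-\Delta_0=\sum_S\kappa(|S|)\operatorname{Var}(\tr\Gamma_SG).
\]
By the Poincar\'e and Bessel inequalities, each variance is at most $M^{-1}\eta^{-4}$. Choose $\delta'>0$ such that at most $M^{1/2}$ sets satisfy $\min(|S|,N-|S|)\le\delta'N$. If $c_\delta$ is small, these sets contribute $o(1)$. For any other $S$, the hypergeometric variable $|A\cap S|$ has variance $v\ge cN$. It is distributed as a sum of independent Bernoulli variables \cite{VM}, so $|\kappa(|S|)|\le\e^{-2v}$. These sets contribute at most $\e^{-2cN}y/\eta=o(y)$ in modulus.
\end{proof}

Next we bound $\Delta_n$ from below, for fixed $n$. For $\zeta\in\mathbb C$, define $v_0=\zeta$ and
\[
b_{k+1}v_{k+1}+b_kv_{k-1}=Ev_k+\delta_{k0},\qquad F_n(\zeta)=1+E\Re\zeta+\sum_{k=0}^nQ^k|v_k|^2,
\]
where $b_k$ are the Jacobi coefficients of $\nu_Q$ and $b_0=0$. Put $\omega_n=(4b_{n+1}^2-E^2)^{1/2}$. We only consider those $n$ for which $\omega_n>0$ on $I$. Let $d$ be the hyperbolic distance on the upper half-plane $\mathbb C_+$.

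\begin{lemma}\label{lem:turan}
There are a continuous function $\zeta_n:I\to\mathbb C_+$ and a constant $c_n>0$ such that
\begin{equation}\label{eq:cosh}
F_n(\zeta)=\omega_n\Im\zeta\,\cosh d(\zeta,\zeta_n)\ge c_n(1+|\zeta|^2)\qquad\text{for }\zeta\in\mathbb C_+ .
\end{equation}
If $Q>0$ and $n$ is fixed, or if $n=0$, then $\Delta_n\ge(1-o(1))F_n(m_N)$.
\end{lemma}

\begin{proof}
Using $b_{k+1}^2-b_k^2=Q^k$, an induction on $n$ gives
\[
F_n=b_{n+1}^2\big(|v_n|^2+|v_{n+1}|^2\big)-Eb_{n+1}\Re(\bar v_nv_{n+1}),\qquad b_{n+1}\Im(\bar v_nv_{n+1})=-\Im\zeta .
\]
Therefore $F_n(\zeta)-\omega_n\Im\zeta=|b_{n+1}v_{n+1}-\frac12(E-\i\omega_n)v_n|^2$. This is the squared modulus of an affine function of $\zeta$, so it equals $a_n|\zeta-\zeta_n|^2$, where $a_n\ge1$ is the coefficient of $|\zeta|^2$ in $F_n$. The symmetry $F_n(\bar\zeta)=F_n(\zeta)$ forces $2a_n\Im\zeta_n=\omega_n$. Now \eqref{eq:cosh} follows from $\cosh d(\zeta,\zeta_n)=1+|\zeta-\zeta_n|^2/(2\Im\zeta\Im\zeta_n)$.

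For $n=0$ we have $\Delta_0=F_0(m_N)-\eta y$, which suffices. Let $Q>0$, so that $q=O(\sqrt N)$. Since $\kappa(0)=1$, \eqref{eq:kraw} can be written as $\kappa(j)=\prod_i\big(1-4j(N-j)/(N^2-r_i^2)\big)$. As $G_k$ has degree at most $kq$, we deduce that, whenever $kq=o(N)$,
\begin{equation}\label{eq:kappak}
\langle G_k,\cS G_k\rangle\ge\kappa_k\|G_k\|_2^2,\qquad\kappa_k:=\Big(1-\frac{4kq}{N-4q}\Big)^{q/2}=\e^{-(2+o(1))kq^2/N}.
\end{equation}
Let $p_k$ be the orthonormal polynomials of $\bar\mu_N$. The matrices $p_k(H)$ are orthonormal, and $p_k(H)$ is a polynomial of degree $k$ in $J$. Bessel's inequality gives $\sum_{k\le l}\|G_k\|_2^2\ge\sum_{k\le l}|\langle p_k(H),G\rangle|^2$ for every $l$. Since $\kappa_k$ is positive and decreasing, summation by parts yields
\[
\Delta_n\ge\Re(1+zm_N)+\sum_{k=0}^n\kappa_k\,|\langle p_k(H),G\rangle|^2 .
\]
The numbers $\langle p_k(H),G\rangle$ start from $m_N$ and satisfy the recursion defining $v_k$, with $z$ in place of $E$ and with the Jacobi coefficients of $\bar\mu_N$. These coefficients converge to $b_k$, and $\kappa_k\to Q^k$. Thus $\Delta_n\ge F_n(m_N)-o(1)(1+|m_N|^2)$, and \eqref{eq:cosh} absorbs the error.
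\end{proof}

For $Q<1$ the two bounds already match, because $\lim_N\Omega_N=\lim_n\omega_n$. For $Q=1$, $\Omega_N$ diverges, and we must follow $\Delta_n$ up to chaos of order $1/\alpha$.

\begin{lemma}\label{lem:growth}
Let $Q=1$. For every fixed large $n$ there is $n_1=n_1(N)$ such that
\[
\Delta_{n_1}\ge\big(1-Cn^{-1/2}-o(1)\big)\frac{\Omega_N}{2\sqrt n}\,\Delta_n,
\]
where $C$ depends only on $I$.
\end{lemma}

\begin{proof}
Put $Q_N=1-2\alpha$ and $[k]=1+Q_N+\dots+Q_N^{k-1}$. Choose $n_1=n/\alpha+O(1)$ with the same parity as $n$. Since $q\to\infty$, we have $n_1q=o(N)$. So \eqref{eq:kappak} gives $\kappa_k\ge(1-o(\alpha k))Q_N^k$, uniformly for $1\le k\le n_1$. In particular, $\kappa_k$ is bounded below in this range, and $\Delta_k$ is nondecreasing.

Let $\beta_k$ be the norm of $\sa^*$ from the chaos of order $k-1$ to that of order $k$, with $\beta_0=0$. Taking matrix adjoints shows that $\sbb^*$ has the same norm. For $X$ in the chaos of order $k$, put $X_A=\Gamma_A\partial_AX$. The commutation relations give
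\[
\|\sa^*X\|_2^2=\|X\|_2^2+\sum_{A,B}\mathsf K_{AB}\langle X_A,X_B\rangle,\qquad\mathsf K_{AB}=\frac{(-1)^{|A\cap B|}}M .
\]
The matrix $\mathsf K$ has Frobenius norm one, and the constant vector is an eigenvector with eigenvalue $Q_N$. It commutes with permutations of the $N$ indices. The nonconstant irreducible components of this action have dimensions $\binom Ni-\binom N{i-1}\ge N-1$, for $1\le i\le q$. The other eigenvalues of $\mathsf K$ are therefore at most $\vartheta=(4\alpha/(N-1))^{1/2}=o(\alpha)$ in modulus. Since $\sum_A\|X_A\|_2^2=k\|X\|_2^2$, we get $\beta_{k+1}^2\le1+\vartheta k+Q_N\beta_k^2$. Hence
\[
\beta_k^2\le(1+\vartheta k)[k].
\]

Let $k\ge1$ and $X=G_0+\dots+G_k$. Projecting $(H-z)G=G(H-z)=\Id$ on each chaos gives
\[
(H-z)X=\Id+\sa^*G_k-\sa G_{k+1},\qquad\sbb G_1=(1+zm_N)\Id,\qquad\sbb^*G_{k-1}=zG_k-\sbb G_{k+1}.
\]
By \eqref{eq:ccr}, $\langle X,\cS X\rangle=\langle(H-\bar z)X,\sbb^*X\rangle-\langle\sbb X,(H-z)X\rangle$. Substituting the three identities, we find
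\[
\Delta_k=\Re\Big[\langle\sa^*G_k,\sbb^*G_k\rangle+\langle\sa G_{k+1},\sbb G_{k+1}-zG_k\rangle-2\i\eta\langle X,\sbb^*X\rangle\Big].
\]
For $n\le k<n_1$, Lemma~\ref{lem:turan} gives $\Delta_k\ge\Delta_n\ge c(1+|m_N|^2)$. Together with \eqref{eq:kappak}, this implies $\|X\|_2^2\le C_n\Delta_k$. As $\eta$ is smaller than every power of $N^{-1}$, the last term is at most $\Delta_k/N$. Thus
\[
(1-N^{-1})\Delta_k\le\big(\beta_{k+1}^2+|z|\beta_{k+1}\big)\big(\|G_k\|_2^2+\|G_{k+1}\|_2^2\big).
\]
On the other hand, $\Delta_{k+1}-\Delta_{k-1}\ge\kappa_{k+1}(\|G_k\|_2^2+\|G_{k+1}\|_2^2)$. Put $h_k=Q_N^k/[k]$. Combining the two inequalities and using $N^{-1}=o(\alpha)$, we obtain
\[
\Delta_k\ge\Delta_{k-2}\Big(1+h_k\big(1-C[k]^{-1/2}-o(\alpha k)\big)\Big)\qquad\text{for }n+2\le k\le n_1 .
\]
The sequence $h_k$ is decreasing, and it satisfies
\[
\log\frac{[k+1]}{[k]}\le h_k\le\frac1k,\qquad\sum_{k>n}h_k[k]^{-1/2}\le2[n]^{-1/2}.
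\]
Multiplying over $k=n+2,n+4,\dots,n_1$ gives
\[
\log\frac{\Delta_{n_1}}{\Delta_n}\ge\frac12\log\frac{[n_1]}{[n+2]}-Cn^{-1/2}-o(1).
\]
Finally, $[n+2]\to n+2$ and $4[n_1]=(1-\e^{-2n}+o(1))\,\Omega_N^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growing}]
We first treat the expectation. There are numbers $\eps_n\to0$ such that, for every fixed large $n$,
\begin{equation}\label{eq:key}
F_n(m_N)\le(1+\eps_n+o(1))\,\omega_ny .
\end{equation}
For $0<Q<1$, this follows from Lemmas~\ref{lem:upper} and~\ref{lem:turan}. For $Q=0$, which includes case (b), we apply these lemmas with $n=0$ and note that $F_n$ and $\omega_n$ do not depend on $n$. For $Q=1$, we apply Lemma~\ref{lem:upper} at $n_1$, and then use Lemmas~\ref{lem:growth} and~\ref{lem:turan} and $\omega_n\sim2\sqrt n$. In each case the error $o(1)(1+|m_N|)$ is absorbed by \eqref{eq:cosh}.

By \eqref{eq:cosh}, the inequality \eqref{eq:key} says that
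\[
\limsup_{N\to\infty}\ \sup_{E\in I}\ \cosh d\big(m_N(E+\i\eta_*),\zeta_n(E)\big)\le1+\eps_n .
\]
So $(\zeta_n)$ is uniformly Cauchy for $d$. It converges to a continuous function $\zeta_\infty:I\to\mathbb C_+$, and $m_N(\cdot+\i\eta_*)\to\zeta_\infty$ uniformly on $I$. The same holds on a slightly larger interval.

The function $f_N(z)=(m_N(z+\i\eta_*)+\i)^{-1}$ is analytic and bounded by one on $\mathbb C_+$, so it is the Poisson integral of its boundary values. It follows that
\[
\lim_{\eta_0\to0}\ \limsup_{N\to\infty}\ \sup_{E\in I,\ 0\le\eta\le\eta_0}\big|f_N(E+\i\eta)-(\zeta_\infty(E)+\i)^{-1}\big|=0 .
\]
For $\eta\ge\eta_0$, the convergence of moments gives $m_N\to m_Q$. Hence $m_Q$ extends continuously to $I$ with boundary value $\zeta_\infty$, and $m_N-m_Q\to0$ uniformly for $E\in I$ and $\eta_*\le\eta\le1$. In particular, $m_N$ is bounded there.

It remains to prove concentration of $s=s_{N,\tau}(z)$, for $\eta_*\le\eta\le1$. For a unit vector $v\in\R^M$, put $X_v=\sum_Av_A\Gamma_A$, so that $v\cdot\nabla s=-M^{-1/2}\tr_\tau(X_vG^2)$. Let $\xi_1,\dots,\xi_N$ be independent uniform signs. Comparing term by term and using Bonami's inequality \cite{Bon}, we get
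\[
\tr X_v^{2k}\le\E\Big(\sum_A|v_A|\prod_{j\in A}\xi_j\Big)^{2k}\le(2k)^{qk}.
\]
H\"older's inequality, with $\tr_\tau|G|^2=\Im s/\eta$ and $\|G\|\le\eta^{-1}$, now gives
\[
|v\cdot\nabla s|\le2(2k)^{q/2}M^{-1/2}\eta^{-1-\frac1{2k}}(\Im s)^{1-\frac1{2k}} .
\]
In case (a), we fix $k\ge1/\eps$ and obtain $|v\cdot\nabla s|\le M^{-\eps/2}|s+\i|$. In case (b), the direct bound $|v\cdot\nabla s|\le2M^{-1/2}\eta^{-2}$ is at most $M^{-1/4}$. In both cases $\log(s+\i)$ is $M^{-c}$-Lipschitz in $J$. By Gaussian concentration, $(s+\i)/(m_N+\i)=1+O(M^{-c/2})$ outside an event of probability $C\exp(-M^c/2)$. Since $s$ and $m_N$ are $\eta_*^{-2}$-Lipschitz in $z$, a union bound over a net of mesh $\eta_*^3$ completes the proof.
\end{proof}

\appendix
\section{Additional technical results}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
(i) Let $\xi\in\{\pm1\}^N$ have $j$ negative entries, and let $e_r$ be its $r$th elementary symmetric function. Then $e_1=N-2j$ and $e_q=M\kappa(j)$. The Krawtchouk recursion $e_1e_r=(r+1)e_{r+1}+(N-r+1)e_{r-1}$ shows that $q!\,e_q$ is the characteristic polynomial, evaluated at $e_1$, of a $q\times q$ Jacobi matrix. This matrix has zero diagonal and off-diagonal entries $\sqrt{r(N-r+1)}\le\sqrt{qN}$, which gives \eqref{eq:kraw}. If $\kappa(j)<0$, then $(N-2j)^2\le4qN$, and so $|\kappa(j)|\le(4qN)^{q/2}/(q!M)$. This is at most $\sigma$, because $q!\ge(q/\e)^q$ and $M\ge(N/q)^q$.

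(ii) For a unit vector $v\in\mathbb C^D$, put $V_k=\sum_{|S|=k}(v^*\Gamma_Sv)^2$. The matrices $\gamma_j\otimes\gamma_j$ are commuting Hermitian involutions. For $t>0$, the product $\prod_j(1+\i t\gamma_j\otimes\gamma_j)$ thus has norm $(1+t^2)^{N/2}$. Its expectation in the vector $v\otimes v$ is
\[
\sum_k\i^k(-1)^{\binom k2}t^kV_k=\sum_{k\text{ even}}t^kV_k+\i\sum_{k\text{ odd}}t^kV_k .
\]
Hence $t^kV_k\le\e^{Nt^2/2}$. Taking $t^2=k/N$ gives $V_k\le(\e N/k)^{k/2}$, and the claim follows from the Cauchy--Schwarz inequality.

(iii) Wick's formula gives $\E\tr H^{2n}\le(2n-1)!!\le2^nn!$, and the odd moments vanish. The first two claims follow, using $\|H\|^N\le D\tr H^N$. The Taylor polynomial of $U(t)$ of order $n-1$ has degree less than $nq$. The expected squared $\|\cdot\|_2$-norm of the remainder is at most $t^{2n}(2n-1)!!/(n!)^2\le(2\e t^2/n)^n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:comm}]
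The function $g(x)$ is the norm of the block row $(\pi_jH(x))_j$, so it is a seminorm. Up to a phase, $\pi_jH(x)$ is $\gamma_j$ times a real combination of the $\Gamma_S$ with $|S|=q-1$. Lemma~\ref{lem:basic}(ii) gives
\[
g(x)^2\le\sum_j\|\pi_jH(x)\|^2\le CM^{-1}N^{(q-1)/2}|x|^2\le C\sigma N^{-1/2}|x|^2 .
\]

Next, $X=\sum_j(\pi_jH)^2$ equals $M^{-1}\sum_{A,B}|A\cap B|J_AJ_B\Gamma_A\Gamma_B$. Gaussian monomials have nonnegative expectations. Hence $\E\tr X^N\le\E Z^N$, where $Z=M^{-1}\sum_{A,B}|A\cap B|J_AJ_B$. This quadratic form is positive semidefinite, with trace $q$ and norm $\lambda=q^2/N$. So $\E\e^{Z/(4\lambda)}\le\e^{q/(2\lambda)}\le\e^N$, and $\E Z^N\le N!\,(4\lambda)^N\e^N\le C^N$. Therefore $\E g(J)^2\le(DC^N)^{1/N}\le C$.

For the commutator bound, let $Y$ be a block row of matrices of degree at most $l$. Put $\mathcal L=\sum_j\pi_j$ and $\partial Y=(\pi_jY)_j$, which is again a block row. For $r\in[-1,1]$, the map $r^{\mathcal L}=\prod_j(\frac{1+r}2+\frac{1-r}2\mathsf F_j)$ is an average of automorphisms. The polynomial $r\mapsto r^{\mathcal L}Y$ has degree at most $l$ and is thus bounded by $\|Y\|$ on $[-1,1]$. Markov's inequality for polynomials gives $\|\mathcal LY\|\le l^2\|Y\|$. Since each $\mathsf F_j$ is an automorphism,
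\[
2\sum_j(\pi_jY)(\pi_jY)^*=(\mathcal LY)Y^*+Y(\mathcal LY)^*-\mathcal L(YY^*),
\]
and so $\|\partial Y\|\le2l\|Y\|$. Write $\pi_S=\prod_{j\in S}\pi_j$. Iterating, we obtain for $r\ge1$
\[
\Big\|\sum_{|S|=r}(\pi_SY)(\pi_SY)^*\Big\|^{1/2}\le(2l)^r\|Y\|,\qquad\Big\|\sum_{|S|=r}(\pi_SH(x))^2\Big\|^{1/2}\le(2q)^{r-1}g(x).
\]
Finally, $\Gamma_BY\Gamma_B=\prod_{j\in B}(1-2\pi_j)Y$ for a single matrix $Y$. Therefore
\[
[H(x),Y]=\sum_{r=1}^q(-2)^r\sum_{|S|=r}(\pi_SY)(\pi_SH(x)),
\]
and the claim follows from the operator Cauchy--Schwarz inequality.
\end{proof}

\begin{thebibliography}{KNNS26}
\small
\bibitem[ACKK25]{ACKK} E. R. Anschuetz, C.-F. Chen, B. T. Kiani, R. King, Strongly interacting fermions are nontrivial yet nonglassy, \emph{Phys. Rev. Lett.} 135 (2025), 030602.
\bibitem[BC26]{BC} L. Benigni, G. Cipolloni, Local law and delocalization for the Sachdev--Ye--Kitaev model, arXiv:2608.03771.
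\bibitem[BKM26]{BKM} A. Basu, P. K. Kothari, S. Midha, Sharp bounds on ground state energy of the SYK model, arXiv:2607.27185.
\bibitem[Bon70]{Bon} A. Bonami, \'Etude des coefficients de Fourier des fonctions de $L^p(G)$, \emph{Ann. Inst. Fourier} 20 (1970), 335--402.
\bibitem[BS91]{BS} M. Bo\.zejko, R. Speicher, An example of a generalized Brownian motion, \emph{Comm. Math. Phys.} 137 (1991), 519--531.
\bibitem[DN86]{DN} J. Dombrowski, P. Nevai, Orthogonal polynomials, measures and recurrence relations, \emph{SIAM J. Math. Anal.} 17 (1986), 752--759.
\bibitem[DS20]{DS} M. Duerinckx, C. Shirley, A new spectral analysis of stationary random Schr\"odinger operators, arXiv:2004.12025.
\bibitem[FTW19]{FTW1} R. Feng, G. Tian, D. Wei, Spectrum of SYK model, \emph{Peking Math. J.} 2 (2019), 41--70.
\bibitem[FTW21]{FTW2} R. Feng, G. Tian, D. Wei, Spectrum of SYK model II: central limit theorem, \emph{Random Matrices Theory Appl.} 10 (2021), 2150037.
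\bibitem[GPSZ26]{GPSZ} D. Gamarnik, F. Pernice, A. Schmidhuber, A. Zlokapa, The free energy limit of the SYK model at high temperature, arXiv:2605.02768.
\bibitem[He26a]{He1} Y. He, Free energy and spectral edge of the SYK model, arXiv:2607.18998.
\bibitem[He26b]{He2} Y. He, On eigenvectors of the SYK model, arXiv:2609.35024.
\bibitem[Kat68]{Kato} T. Kato, Smooth operators and commutators, \emph{Studia Math.} 31 (1968), 535--546.
\bibitem[Kit15]{Kit} A. Kitaev, A simple model of quantum holography, talks at KITP, 2015.
\bibitem[KNNS26]{KNNS} Y. Kamijima, S. Nakajima, R. Noda, K. Sasaya, A central limit theorem for high-temperature SYK model: a case study on mathematical research using AI and Lean, arXiv:2610.18440.
\bibitem[Mou81]{Mou} E. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators, \emph{Comm. Math. Phys.} 78 (1981), 391--408.
\bibitem[Pen67]{Pen} O. Penrose, Convergence of fugacity expansions for classical systems, in \emph{Statistical Mechanics: Foundations and Applications}, Benjamin, 1967.
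\bibitem[Put67]{Put} C. R. Putnam, \emph{Commutation Properties of Hilbert Space Operators and Related Topics}, Springer, 1967.
\bibitem[Shl04]{Shl} D. Shlyakhtenko, Some estimates for non-microstates free entropy dimension with applications to $q$-semicircular families, \emph{Int. Math. Res. Not.} (2004), 2757--2772.
\bibitem[SY93]{SY} S. Sachdev, J. Ye, Gapless spin-fluid ground state in a random quantum Heisenberg magnet, \emph{Phys. Rev. Lett.} 70 (1993), 3339--3342.
\bibitem[TS26]{TS} Y. Tao, H. Shen, Structural lower bounds for quantum property estimation with persistent memory, arXiv:2611.05792.
\bibitem[Vaa85]{Vaa} J. D. Vaaler, Some extremal functions in Fourier analysis, \emph{Bull. Amer. Math. Soc.} 12 (1985), 183--216.
\bibitem[VM82]{VM} V. A. Vatutin, V. G. Mikhailov, Limit theorems for the number of empty cells in an equiprobable scheme for group allocation of particles, \emph{Theory Probab. Appl.} 27 (1982), 734--743.
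\bibitem[Zlo26]{Zlo} A. Zlokapa, A rigorous quasipolynomial-time classical algorithm for SYK thermal expectations, arXiv:2604.21089.
\end{thebibliography}

\end{document}
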